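\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbf E}
\newcommand{\ba}{\mathbf a}
\newcommand{\Ex}{\mathcal E}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}

\title[Non-Bernoulli Equilibrium Dynamics]{Non-Bernoulli Equilibrium Dynamics for One-Dimensional Mixtures with Hard Core or Singular Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Newtonian dynamics, in thermal equilibrium, of infinitely many impenetrable particles on the line which belong to at least two species. The ideal gas, the harmonic crystal and several other infinite mechanical systems are known to be Bernoulli flows. We prove that the equilibrium flow of a mixture is never Bernoulli. For hard rods of equal mass and different lengths we show that it is nevertheless a Kolmogorov flow of infinite entropy. Moreover, for these systems the mixing entropy per unit length, multiplied by the square root of the self-diffusion coefficient, is an isomorphism invariant. In particular, the flows of one and the same mixture at different temperatures are not isomorphic.

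The failure of the Bernoulli property is obtained for arbitrary masses, for nearest neighbour potentials of finite range with a hard core or a singularity, and at every temperature and pressure. Neither integrability nor any mixing property of the dynamics is assumed.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{VS71} and \cite{Si72a}, Volkovysskii and Sinai proved that the infinite ideal gas and the infinite system of identical hard rods are, in equilibrium, Kolmogorov flows (K-flows). The stronger Bernoulli property was then found for the ideal gas (see \cite{GLA75}), for hard rods with effective velocities bounded away from zero \cite{AGL75}, for harmonic crystals with absolutely continuous spectrum \cite{LL75}, and for a half-infinite gas containing a heavy particle \cite{Bo86}. All Bernoulli flows of infinite entropy are isomorphic \cite{Or74}. In such examples the abstract flow therefore retains nothing of the physics, and in \cite{Go75} the space translations were added in order to tell systems apart. For finitely many hard balls the K-property implies the Bernoulli property \cite{CH96}, and Ornstein \cite{Or89} expected most naturally occurring chaotic systems to be Bernoulli.

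This leaves the isomorphism problem for infinite mechanical systems. Is a translation invariant particle system whose equilibrium dynamics is a K-flow necessarily Bernoulli? Can its isomorphism class depend on quantities such as the temperature or a transport coefficient? To our knowledge these questions have remained open for interacting particles. Our aim is to show that the answers are no and yes, respectively.

The systems we study consist of particles at positions $\cdots\le x_i\le x_{i+1}\le\cdots$. Particle $i$ has a species $a_i$ and a mass $m_{a_i}$, and with $r_i:=x_{i+1}-x_i$ the motion is given by
\begin{equation}\label{eqn:newton}
m_{a_i}\ddot x_i=\phi'_{a_ia_{i+1}}(r_i)-\phi'_{a_{i-1}a_i}(r_{i-1}),\quad i\in\Z,
\end{equation}
together with elastic collisions at hard cores. Since particles cannot pass each other, the sequence $\ba=(a_i)_{i\in\Z}$ never changes. An observer at the origin sees at time $t$ the part of $\ba$ near the label
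\begin{equation}\label{eqn:J}
J_t:=\max\{i\in\Z\,|\,x_i(t)\le0\}.
\end{equation}
This resembles a random walk in a random scenery, which was shown to be non-Bernoulli by Kalikow \cite{Ka82}. In the degenerate case of an ideal gas whose particles carry dynamically irrelevant colours, $J$ is in fact a simple random walk independent of $\ba$, and one is essentially in his situation. Kalikow's theorem was extended to other skew products in \cite{Ru88}, \cite{dHS97}, \cite{DDKN22}. Austin \cite{Au14}, following a relative version due to Aaronson \cite{Aa12}, showed for a class of them that the entropy of the scenery is an invariant. In these works the walk is independent of the scenery and has strong stochastic properties. In a mixture the masses and potentials which drive $J$ are determined by the scenery itself, and we have no limit theorem for \eqref{eqn:newton} in general. We therefore have to answer three questions.

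The first question is what can be said about $J$ without solving \eqref{eqn:newton}. We compare the displacement of a tagged particle with the uniform motion of a large block of particles around it. (For interacting Brownian particles, the displacement of a tagged particle is expressed through averages over many particles in \cite{DFGW89} and \cite{CFG11}.) The velocity of the centre of mass of the block is small, which gives $J_t=o(t)$. It is also Gaussian and independent of the relative motion, so that by Galilean covariance $J_t$ is unlikely to be close to $0$. This is done in Section \ref{sec:displacement}.

The second question is whether so little information suffices to exclude the Bernoulli property. In Section \ref{sec:excess} we show that it does. As in \cite{Au14}, we consider the mutual information between past and future, and we read the scenery along discrete Cantor sets of times, a device going back to \cite{Ka82}. The metric arguments of those papers are replaced by two entropy inequalities, which allow arbitrary dependence between $J$ and $\ba$.

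The third question is whether the flows in question can be K-flows, and what distinguishes them from each other. In Section \ref{sec:rods} we answer it for hard rods of equal mass and different lengths. Time correlations in hard rod mixtures were studied in \cite{ALM78}. Each of our rods keeps its length, in contrast to the model of \cite{FFGS22}, where lengths are exchanged along with the velocities.

The main results are the following:
\begin{itemize}
\item The equilibrium flow of a one-dimensional mixture is not Bernoulli, see Theorem \ref{thm:unbounded} and Theorem \ref{thm:main}(i).
\item For hard rods of equal mass it is a K-flow of infinite entropy, see Propositions \ref{prop:K} and \ref{prop:upper}.
\item For these systems an isomorphism invariant $\kappa$ takes the value $4\rho h_\alpha\sqrt{D/\pi}$. Here $\rho$ is the density, $h_\alpha$ the mixing entropy per particle and $D$ the self-diffusion coefficient, see Theorem \ref{thm:main}(ii).
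\end{itemize}

The first result covers non-integrable systems, such as hard points with two different masses and truncated Lennard-Jones mixtures. The K-property and the value of $\kappa$ are proved only for hard rods of equal mass.

\section{Assumptions on the interaction and some preliminaries}\label{sec:conditions}

Let $A$ be a finite set of species with $\sharp A\ge2$, and let $m_a>0$, $a\in A$. For $a,b\in A$ the potential $\phi_{ab}:\R\to\R\cup\{\infty\}$ acts between a particle of species $a$ and its right neighbour of species $b$. We assume:
\begin{enumerate}
\item[(NP)] (\emph{no passing}) For some $d_{ab}\ge0$ we have $\phi_{ab}=\infty$ on $(-\infty,d_{ab})$, while $\phi_{ab}$ is finite and $C^2$ on $(d_{ab},\infty)$.
\item[(C)] (\emph{contact}) Either $\phi_{ab}(r)\to\infty$ as $r\downarrow d_{ab}$, or $\phi_{ab}$ is $C^2$ on $[d_{ab},\infty)$. In the second case the two particles collide elastically at distance $d_{ab}$.
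\item[(FR)] (\emph{finite range}) For some $R>\max d_{ab}$ all $\phi_{ab}$ vanish on $[R,\infty)$.
\end{enumerate}

\begin{remark}
The potentials are bounded below and may have an attractive part. If $R\le2\min d_{ab}$, a pair interaction automatically involves nearest neighbours only.
\end{remark}

We use the transfer matrix description of the Gibbs measure. Fix an inverse temperature $\beta>0$, a pressure $p/\beta>0$ and weights $z_a>0$. Constants $0<c,C<\infty$ depend only on these data and on the model, unless stated otherwise. The matrix $\mathsf M_{ab}:=z_a\int e^{-\beta\phi_{ab}(r)-pr}\,dr$ has positive entries. If $\mathsf M\psi=\lambda_0\psi$ with $\psi>0$, then $\Pi_{ab}:=\mathsf M_{ab}\psi_b/(\lambda_0\psi_a)$ is a stochastic matrix with positive entries.

Let $\Omega$ be the set of sequences $\omega=(a_i,r_i,v_i)_{i\in\Z}$ in $A\times[0,\infty)\times\R$ with $\sum_{i>0}r_i=\sum_{i<0}r_i=\infty$, and let $S$ be the left shift. Define $\mu^0$ on $\Omega$ as follows. The sequence $\ba$ is the stationary Markov chain with transition matrix $\Pi$. Given $\ba$, all gaps $r_i$ and velocities $v_i$ are independent, $r_i$ has density proportional to $e^{-\beta\phi_{a_ia_{i+1}}(r)-pr}$, and $v_i$ is centred Gaussian with variance $(\beta m_{a_i})^{-1}$. We write $\E^0$ for the expectation and put $\rho:=1/\E^0r_0$.

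A labelled configuration is a point $(\omega,x_0)$ of $\hat\Gamma:=\Omega\times\R$, with positions $x_{i+1}=x_i+r_i$. The measure $\hat\mu:=\rho\,\mu^0\otimes dx_0$ is invariant under the relabelling $\hat S(\omega,x_0):=(S\omega,x_0+r_0)$. The configuration space $\Gamma:=\hat\Gamma/\hat S$ is identified with the fundamental domain $\{x_0\le0<x_1\}$. The restriction $\mu$ of $\hat\mu$ to $\Gamma$ is the translation invariant Gibbs measure of density $\rho$, and $\E$ denotes its expectation. Under $\mu$ the law of $\omega$ is $\rho\,r_0\,\mu^0$.

Let $\nu$ be the law of $\ba$ under $\mu$. For finite $V\subset\Z$ let $[\ba|_V]$ be the set of sequences which agree with $\ba$ on $V$. The measure $\nu$ has a bounded density with respect to the law of the Markov chain, and all entries of all positive powers of $\Pi$ are at most $\theta:=\max\Pi_{ab}<1$. Hence
\begin{equation}\label{eqn:cylinder}
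\nu[\ba|_V]\le C\theta^{\sharp V}.
\end{equation}

Now let $T$ be an automorphism of a standard probability space. By a partition we mean a measurable function $Q$ with finitely many values. We write $Q_F:=(Q\circ T^t)_{t\in F\cap\Z}$. Shannon entropy, mutual information and the entropy rate are denoted by $H$, $I$ and $h(T,Q)$. The \emph{excess entropy} of $Q$ is
$$
\Ex_n(Q):=H(Q_{[0,n)})-n\,h(T,Q)=I(Q_{[0,n)};Q_{(-\infty,0)}).
$$
A family of partitions is called dense if for every partition $P$ and every $\varepsilon>0$ it contains a $Q$ such that $\{Q\ne P\}$ has probability less than $\varepsilon$.

\begin{definition}
$\kappa(T)\in[0,\infty]$ is the infimum of all $x\geq0$ for which the partitions $Q$ with $\limsup_{n\to\infty}n^{-1/2}\Ex_n(Q)\le x$ form a dense family.
\end{definition}

By its definition, $\kappa$ is an isomorphism invariant.

\begin{lemma}\label{lem:bernoulli}
If $T$ is isomorphic to a Bernoulli shift, of finite or infinite entropy, then the partitions with $\sup_n\Ex_n(Q)<\infty$ are dense. In particular $\kappa(T)=0$.
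\end{lemma}
\begin{proof}
The partitions depending on finitely many of the independent coordinates are dense. For such a $Q$ there is $m$ such that $Q_{[m,\infty)}$ is independent of $Q_{(-\infty,0)}$, and then $\Ex_n(Q)\le H(Q_{[0,m)})$ for all $n$.
\end{proof}

We also use the following classical facts, see \cite{Ro67} for the first two and \cite{Ru76} for the third.
\begin{enumerate}
\item[(K1)] For a partition $Q$, the tail $\sigma$-fields $\bigcap_m\sigma(Q_{[m,\infty)})$ and $\bigcap_m\sigma(Q_{(-\infty,-m]})$ coincide up to null sets.
\item[(K2)] If a refining sequence of partitions generates the $\sigma$-field and each of them has a trivial tail, then $T$ is a K-automorphism.
\item[(K3)] A flow is a K-flow if its time one map is a K-automorphism.
\end{enumerate}

\section{The existence of the equilibrium flow}\label{sec:existence}

We construct the dynamics by Sinai's cluster method \cite{Si72b}. The details are included because we need a quantitative form of local Galilean covariance.

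\subsection{The environment flow}

By a finite system we mean the particles with labels in a finite interval, moving with energy
$$
\sum_i\tfrac12m_{a_i}v_i^2+\sum_i\big(\phi_{a_ia_{i+1}}(r_i)+\beta^{-1}p\,r_i\big),
$$
where the second sum runs over the gaps between these particles. Thus the two outermost particles are pushed inwards by the constant force $p/\beta$, and the others obey \eqref{eqn:newton}. At bounded energy, and modulo the centre of mass, this is the motion of a point in a bounded part of a polyhedron, with a $C^1$ force and elastic reflections. For almost every initial state it is defined for all times, with locally finitely many collisions, all binary and non-grazing, and it preserves energy and Lebesgue measure \cite{MPPP76}. Only such solutions are considered below. Letting the labels $-N,\dots,N$ move in this way and keeping the other coordinates of $\omega$ fixed, we obtain a $\mu^0$-preserving flow $U^N_t$.

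For $L\in\N$, a state of a finite system is called $L$-regular if all $\frac12m_{a_i}v_i^2$ and all $\phi_{a_ia_{i+1}}(r_i)$ are at most $L$, and among any $L$ consecutive gaps one exceeds $R+1$. Under $\mu^0$, a system of $n$ particles fails to be $L$-regular with probability at most $Cne^{-cL}$. We say that two states \emph{$\xi$-agree} on an interval of labels if they have the same species and the same gaps there, and the velocities of the second exceed those of the first by $\xi$.

\begin{lemma}\label{lem:cone}
There is $c_1>0$ such that the following holds with $\delta:=c_1/L$. Suppose that two finite systems $\xi$-agree on $\{|i|\le n\}$ at time $0$ and are both $L$-regular at the times $j\delta$, $|j|\le m$, where $mL\le n$. Then they $\xi$-agree on $\{|i|\le n-mL\}$ for all $|t|\le m\delta$.
\end{lemma}
\begin{proof}
Cut an $L$-regular state at all gaps exceeding $R+1$. The resulting clusters have at most $L$ particles. Until some particle has moved by $1/4$ the clusters do not interact, and the boundary forces do a bounded amount of work. Since the potentials are bounded below, the kinetic energy of each cluster stays below $CL^2$ during this time, and all speeds stay below $CL$. Hence this time is at least $\delta=c_1/L$.

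Our two systems have a common cut among the gaps $r_{-n},\dots,r_{-n+L-1}$ and another one among $r_{n-L},\dots,r_{n-1}$. The particles between these cuts include those with $|i|\le n-L$ and do not include an outermost particle of either system. For $|t|\le\delta$ they form an isolated Newtonian system in both cases, so by Galilean covariance they continue to $\xi$-agree. Repeat this $m$ times in each time direction.
\end{proof}

\begin{proposition}\label{prop:env}
For $\mu^0$-a.e.~$\omega$, each coordinate of $U^N_t\omega$ is independent of $N$ for large $N$, locally uniformly in $t$. The limits $U_t$ preserve $\mu^0$ and fulfill $U_sU_t=U_{s+t}$ and $U_tS=SU_t$ almost surely. Put $X_i(t,\omega):=\int_0^tv_i(U_s\omega)\,ds$. There are sets $G_N$ with $\mu^0(G_N)\ge1-CN^{-2}$ such that for large $N$
\begin{equation}\label{eqn:boost}
X_0(t,\omega')=X_0(t,\omega)+\xi t,\quad|t|\le N^{4/5},
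\end{equation}
whenever $\omega,\omega'\in G_N$ $\xi$-agree on $\{|i|\le N\}$.
\end{proposition}
\begin{proof}
Take $L:=\lceil\log^2N\rceil$ and $m:=\lfloor N/(4L)\rfloor$, so that $m\delta\ge N^{4/5}$ for large $N$. Let $G_N'$ be the event that the finite systems $U^N_{j\delta}\omega$ and $U^{N+1}_{j\delta}\omega$ are $L$-regular for $|j|\le m$. By invariance of $\mu^0$, its complement has probability at most $CN^2e^{-cL}\le CN^{-3}$. On $G_N'$, Lemma \ref{lem:cone} shows that the two systems $0$-agree on $\{|i|\le N/2\}$ for $|t|\le N^{4/5}$. Hence on $G_N:=\bigcap_{N'\ge N}G'_{N'}$ the limit exists, and $U_t\omega$ and $U^N_t\omega$ $0$-agree for these labels and times. Another application of Lemma \ref{lem:cone} gives \eqref{eqn:boost}.

The maps $U_t$ preserve $\mu^0$ because the $U^N_t$ do. The group property follows by applying Lemma \ref{lem:cone} to the finite systems started from $U_t\omega$ and from $U_t^N\omega$, both of which have law $\mu^0$, and letting $N\to\infty$. Commutation with $S$ follows in the same way from the systems with labels $-N,\dots,N$ and $-N+1,\dots,N+1$.
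\end{proof}

\subsection{The flow on configuration space}

The paths $x_i(t):=x_i+X_i(t)$ solve \eqref{eqn:newton}. The corresponding flow $(\omega,x_0)\mapsto(U_t\omega,x_0+X_0(t))$ on $\hat\Gamma$ preserves $\hat\mu$ and commutes with $\hat S$. It therefore induces a measurable $\mu$-preserving flow $(T_t)_{t\in\R}$ on $\Gamma$, the \emph{equilibrium flow}. In terms of the fundamental domain, $T_t$ moves the particles and then relabels by $\hat S^{J_t}$, with $J_t$ as in \eqref{eqn:J}. Consequently
\begin{equation}\label{eqn:cocycle}
J_0=0,\qquad J_{t+s}=J_t+J_s\circ T_t,\qquad a_i\circ T_t=a_{i+J_t}.
\end{equation}
From now on $T:=T_1$, and $J_t$ is considered at integer times only.

\section{The displacement of the tagged particle and the uniform motion of a block}\label{sec:displacement}

The next theorem contains all the dynamical information needed to exclude the Bernoulli property.

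\begin{theorem}\label{thm:displacement}
Assume (NP), (C) and (FR).
\begin{enumerate}
\item $\E|J_t|\le Ct^{2/3}$ for $t\ge1$. Moreover, $J_t/t\to0$ $\mu$-a.s.~as $t\to\pm\infty$, and $\E\max_{0\le t\le n}|J_t|=o(n)$.
\item $\mu(|J_t|\le w)\le Cw\,t^{-1/3}$ for all integers $t,w\ge1$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) For $0\le i<N$ we have $X_i(t)-X_0(t)=\sum_{0\le j<i}(r_j(t)-r_j(0))$. Averaging over $i$ and using the invariance of $\mu^0$, we obtain
$$
\E^0|X_0(t)|\le t\,\E^0\Big|\frac1N\sum_{0\le i<N}v_i\Big|+2N\,\E^0r_0\le C\big(tN^{-1/2}+N\big).
$$
Take $N=\lceil t^{2/3}\rceil$. The number $|J_t|$ counts the labels $i$ for which exactly one of $x_i(0)$, $x_i(t)$ is positive. Summation over $i$ turns the integral over $\Gamma$ into one over $\hat\Gamma$, so $\E|J_t|=\rho\,\E^0|X_0(t)|\le Ct^{2/3}$.

By \eqref{eqn:cocycle} and Birkhoff's theorem, $J_t/t$ converges almost surely and in $L^1$ as $t\to\pm\infty$, and by the bound just shown the limit is $0$. Hence $n^{-1}\max_{0\le t\le n}|J_t|\to0$ almost surely. These variables are dominated by the uniformly integrable ergodic averages of $|J_1|$, so they also converge in $L^1$.

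(ii) We may assume that $t$ is large. Let $N:=\lceil t^{5/4}\rceil$ and let $\bar v$ be the velocity of the centre of mass of the particles $|i|\le N$. Under $\mu^0$, condition on all species, all gaps, the $v_i$ with $|i|>N$ and the $v_i-\bar v$ with $|i|\le N$. Then $\bar v$ is Gaussian with variance $(\beta\sum_{|i|\le N}m_{a_i})^{-1}$, so its density is at most $C\sqrt N$. By \eqref{eqn:boost}, the values of $\bar v$ for which $\omega\in G_N$ and $|X_0(t)|\le u$ form a set of diameter at most $2u/t$. Therefore
\begin{equation}\label{eqn:small}
\mu^0(|X_0(t)|\le u)\le Cu\sqrt N/t+CN^{-2}\le Cu\,t^{-3/8},\quad u\ge1.
\end{equation}
If $|J_t|\le w$, then $|X_0(t)|\le r_0(0)+\sum_{|i|\le w}r_i(t)$. The event that one of these $2w+2$ gaps exceeds $\log^2t$ has $\mu^0$-probability at most $Cwe^{-p\log^2t}$, and hence, by the Cauchy-Schwarz inequality, $\mu$-probability at most $Cw/t$. Outside this event the density $\rho\,r_0$ is at most $\rho\log^2t$. Now \eqref{eqn:small} yields $\mu(|J_t|\le w)\le Cw\,t^{-3/8}\log^4t$.
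\end{proof}

An integer valued variable $Z$ has entropy at most $C+\log(1+\E|Z|)$. Thus part (i) implies
\begin{equation}\label{eqn:HJ}
H(J_t)\le C+\log t,\quad t\ge1.
\end{equation}

\section{Excess entropy and the order of the species}\label{sec:excess}

For an integer $w\ge2$ let $P_w:=(a_0,\dots,a_{w-1})$. By Fano's inequality there is $\varepsilon_w>0$ such that $\mu(Q\ne P_w)<\varepsilon_w$ implies $H(P_w\,|\,Q)\le1$. The aim of this section is the following result.

\begin{theorem}\label{thm:unbounded}
Assume (NP), (C) and (FR). If $w$ is large enough, every partition $Q$ with $\mu(Q\ne P_w)<\varepsilon_w$ fulfills $\sup_n\Ex_n(Q)=\infty$.
\end{theorem}

The proof is given after three lemmas. The first one says that, because the observer meets new particles at a sublinear rate, information about $\ba$ must appear as excess entropy.

\begin{lemma}\label{lem:info}
For every partition $Q$ and $n\in\N$ we have $I(Q_{[0,n)};\ba)\le\Ex_n(Q)+H(J_n)$.
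\end{lemma}
\begin{proof}
Put $B:=Q_{[0,n)}$ and $W:=(a_i)_{|i|\le u}$ for some $u\in\N$. By \eqref{eqn:cocycle}, the sequence $(W\circ T^{jn})_{0\le j<m}$ is determined by $(J_n\circ T^{jn})_{0\le j<m}$ and the $a_i$ with $|i|\le u+\max_{j<m}|J_{jn}|$. So its entropy is at most
$$
mH(J_n)+\Big(2u+1+2\,\E\max_{0\le j<m}|J_{jn}|\Big)\log\sharp A.
$$
Theorem \ref{thm:displacement}(i) gives $h(T^n,W)\le H(J_n)$. Hence
$$
n\,h(T,Q)=h(T^n,B)\le h(T^n,W)+H(B\,|\,W)\le H(J_n)+H(B)-I(B;W).
$$
Letting $u\to\infty$ proves the assertion.
\end{proof}

For a set of integer times $F=\{0=t_0<t_1<\dots<t_{m}\}$ define
$$
\cost(F):=\sharp F+\sum_{j=1}^m\log(t_j-t_{j-1}),\qquad V(F):=\bigcup_{t\in F}\{J_t,\dots,J_t+w-1\}.
$$
Thus $V(F)$ is the random set of labels inspected by $P_w$ at the times in $F$.

\begin{lemma}\label{lem:reading}
If $\mu(Q\ne P_w)<\varepsilon_w$ and $0\in F\subset\{0,\dots,n-1\}$, then
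$$
\Ex_n(Q)\ge\E\big[-\log\nu[\ba|_{V(F)}]\big]-C\cost(F)-\log n,
$$
with $C$ independent of $w$, $Q$, $F$ and $n$.
\end{lemma}
\begin{proof}
Let $O:=(J_t,P_w\circ T^t)_{t\in F}$ and $B:=Q_{[0,n)}$. The discrete variable $O$ determines the cylinder $[\ba|_{V(F)}]$, and the conditional law of $\ba$ given $O$ is concentrated on this cylinder. The relative entropy of that law with respect to $\nu$ is therefore at least $-\log\nu[\ba|_{V(F)}]$. Taking expectations, we get
$$
\E\big[-\log\nu[\ba|_{V(F)}]\big]\le I(O;\ba)\le I(B;\ba)+H(O\,|\,B).
$$
By \eqref{eqn:cocycle}, stationarity and \eqref{eqn:HJ},
$$
H(O\,|\,B)\le\sum_{j}H(J_{t_j-t_{j-1}})+\sharp F\cdot H(P_w\,|\,Q)\le C\cost(F).
$$
It remains to apply Lemma \ref{lem:info} and \eqref{eqn:HJ} to $I(B;\ba)$.
\end{proof}

We need sets $F$ of small cost on which the inspected windows rarely overlap. For $k\in\N$ put
$$
K_k:=\Big\{\sum_{l=1}^k\epsilon_lw^{6l}\,\Big|\,\epsilon_1,\dots,\epsilon_k\in\{0,1\}\Big\}\subset[0,w^{6(k+1)}).
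$$

\begin{lemma}\label{lem:cantor}
We have $\sharp K_k=2^k$, $\cost(K_k)\le C2^k\log w$, and for each $s\in K_k$
$$
\sum_{t\in K_k\setminus\{s\}}\mu(|J_t-J_s|\le w)\le C/w.
$$
\end{lemma}
\begin{proof}
If the highest digit in which $s,t\in K_k$ differ is $\epsilon_l$, then $|t-s|\ge w^{6l}/2$. For given $s$ there are $2^{l-1}$ such $t$. By Theorem \ref{thm:displacement}(ii) the sum is at most $Cw\sum_{l\ge1}2^lw^{-2l}\le C/w$. Among the pairs of consecutive elements of $K_k$ there are $2^{k-l}$ with highest differing digit $\epsilon_l$, and their distance is at most $w^{6l}$. So $\cost(K_k)\le2^k+6\log w\sum_{l}l\,2^{k-l}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
By Lemma \ref{lem:cantor}, the window of a given $s\in K_k$ is disjoint from all others with probability at least $1-C/w$. Hence $\E\,\sharp V(K_k)\ge2^k(w-C)$. Lemma \ref{lem:reading} with $F=K_k$ and $n=w^{6(k+1)}$, together with \eqref{eqn:cylinder}, gives
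$$
\Ex_n(Q)\ge2^k\big((w-C)\log(1/\theta)-C\log w\big)-C-6(k+1)\log w.
$$
For large $w$ the coefficient of $2^k$ is positive. Let $k\to\infty$.
\end{proof}

\section{The Kolmogorov property and the value of $\kappa$ for hard rods}\label{sec:rods}

In this section all masses are $1$ and a particle of species $a$ is a rod of length $\ell_a\ge0$, whose position is its left end point. That is, $d_{ab}=\ell_a$ and $\phi_{ab}=0$ on $[\ell_a,\infty)$. Under $\mu^0$ the species are independent with law $\alpha_a$ proportional to $z_ae^{-p\ell_a}$, and the free gaps $r_i-\ell_{a_i}$ are exponential with parameter $p$. We put $\bar\ell:=\sum\alpha_a\ell_a$, $\ell_*:=\max\ell_a$, $\iota(a):=-\log\alpha_a$ and $h_\alpha:=\sum\alpha_a\iota(a)$. Then $\rho=p/(1+p\bar\ell)$. Moreover, let
\begin{equation}\label{eqn:D}
D:=\frac1{p\sqrt{2\pi\beta}}=\frac{1-\rho\bar\ell}{\rho\sqrt{2\pi\beta}},\qquad\sigma:=\rho\sqrt{2D}.
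\end{equation}
The number $D$ is the self-diffusion coefficient of a tagged rod, see \cite{Je65}, \cite{Sp69} and the contraction below.

\subsection{Contracted coordinates}

As in \cite{Si72a}, \cite{AGL75}, we remove the lengths. Let $\Lambda_0:=0$, $\Lambda_{i+1}:=\Lambda_i+\ell_{a_i}$ and $y_i:=x_i-\Lambda_i$. A labelled configuration is described by
$$
\Xi:=\{(y_i,v_i)\,|\,i\in\Z\},\qquad q:=\max\{i\,|\,y_i\le0\},\qquad\ba.
$$
We call $(y,v)\in\Xi$ a line and identify it with $t\mapsto y+vt$. Collisions exchange velocities. Also, $\sup_{|s|\le t}|X_i(s)|$ is integrable and stationary in $i$, hence $o(|i|)$, so the $y_i(s)$ do not accumulate. It follows that the $y_i(t)$ are the positions of the lines at time $t$ in increasing order. Thus $N_t(z):=\max\{i\,|\,y_i(t)\le z\}$ is given by
\begin{equation}\label{eqn:N}
N_t(z)=q+\sum_{(y,v)\in\Xi}\big(1_{\{y>0,\,y+vt\le z\}}-1_{\{y\le0,\,y+vt>z\}}\big).
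\end{equation}
We have $J_t\ge j$ if and only if $N_t(-\Lambda_j)\ge j$, and so
\begin{equation}\label{eqn:JN}
J_t=j\quad\Longleftrightarrow\quad N_t(-\Lambda_{j+1})\le j\le N_t(-\Lambda_j).
\end{equation}
If $J_t=j$, the configuration at time $t$, relabelled so as to lie in $\Gamma$, has the coordinates
\begin{equation}\label{eqn:timet}
\{(y+vt+\Lambda_j,v)\,|\,(y,v)\in\Xi\},\qquad N_t(-\Lambda_j)-j,\qquad(a_{i+j})_{i\in\Z}.
\end{equation}

Let $\mathsf P$ be the Poisson measure with intensity $p\,dy\otimes\mathcal N(0,\beta^{-1})(dv)$. By the Mecke formula \cite[Theorem 4.1]{LP17}, in the coordinates $(\Xi,q,\ba)$,
\begin{equation}\label{eqn:product}
\hat\mu=\frac\rho p\;\mathsf P\otimes(\text{counting measure on }\Z)\otimes\alpha^{\otimes\Z}.
\end{equation}
The domain $\Gamma$ is given by $0\le q\le\sharp\{(y,v)\in\Xi\,|\,-\ell_{a_0}<y\le0\}$. Let $\Xi_0$ consist of the lines with $-\ell_*<y\le0$. Then under $\mu$ the process $\Xi\setminus\Xi_0$ is Poisson outside this strip and independent of $(\Xi_0,q,\ba)$. Furthermore, $0\le q\le\sharp\Xi_0$, all moments of $\sharp\Xi_0$ are finite, and $\nu$ has density $(1+p\ell_{a_0})/(1+p\bar\ell)$ with respect to $\alpha^{\otimes\Z}$.

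A partition of $\Gamma$ is called \emph{local of radius $u\ge1$} if it is a function of $q$, of $(a_i)_{|i|\le u}$ and of the numbers of points of $\Xi$ in finitely many rectangles $(y',y'']\times(v',v'']$ with $|y'|,|y''|\le u$. Some refining sequence of local partitions generates the $\sigma$-field, and the local partitions are dense.

The following estimates are proved in the appendix.

\begin{lemma}\label{lem:current}
\begin{enumerate}
\item $\E\max_{0\le t\le n}J_t^2\le Cn$, and $(n^{-1/2}J_{\lfloor ns\rfloor})_{0\le s\le1}$ converges in law to $\sigma$ times a standard Brownian motion.
\item $\mu\big(|J_t|>n^{1/4}+|t|^{3/5}\text{ for some }t\in\Z\big)\le Cn^{-2}$.
\item $\limsup_{t\to\infty}\sqrt{2\pi\sigma^2t}\,\mu(J_t=j)$ is at most $1$ for $j\ne0$, and finite for $j=0$.
\end{enumerate}
\end{lemma}

Let $\mathcal R_n$ be the smallest interval of integers containing $J_0,\dots,J_{n-1}$. The range of a standard Brownian motion on $[0,1]$ has mean length $\sqrt{8/\pi}$. By part (i), $n^{-1/2}\sharp\mathcal R_n$ is uniformly integrable. Using also $0\in\mathcal R_n$ and the strong law of large numbers for $\ba$, we find
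\begin{equation}\label{eqn:range}
\frac{\E\,\sharp\mathcal R_n}{\sqrt n}\to\sigma\sqrt{8/\pi},\qquad\frac1{\sqrt n}\,\E\sum_{i\in\mathcal R_n}\iota(a_i)\to\kappa_0:=h_\alpha\sigma\sqrt{8/\pi}=4\rho h_\alpha\sqrt{D/\pi}.
\end{equation}

\subsection{The Kolmogorov property}

\begin{proposition}\label{prop:K}
The equilibrium flow of the hard rod mixture is a K-flow.
\end{proposition}
\begin{proof}
We use a version of Hopf's argument. By (K2) and (K3) it suffices to show that a local partition $Q$ has a trivial tail. Let $f(\Xi,q,\ba)$ be the indicator function of a tail event, lifted to $\hat\Gamma$. By (K1), $f$ has a version $f^+$ which is a function of the sequence $Q_{[0,\infty)}$ unaffected by changes of finitely many entries, and a version $f^-$ with the same property for $Q_{(-\infty,0]}$.

Add a line $(y,v)$ with $v\ne0$ to $\Xi$, and add
$$
\chi^\pm(y,v):=1_{\{y\le0,\,\pm v>0\}}-1_{\{y>0,\,\pm v<0\}}
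$$
to $q$. As $t\to\pm\infty$, the new line is eventually outside $\{|z|\le|vt|/2\}$, and by \eqref{eqn:N} the function $N_t$ is then unchanged on this set. Since $J_t=o(|t|)$ almost everywhere, \eqref{eqn:JN} and \eqref{eqn:timet} show that $J_t$ and $Q\circ T^t$ are eventually unchanged. So $f^\pm$ is unchanged. By the Mecke formula and \eqref{eqn:product}, the modified configuration avoids any given null set for almost all $(\Xi,q,\ba)$ and $(y,v)$. Hence, for both signs,
$$
f\big(\Xi\cup\{(y,v)\},q+\chi^\pm(y,v),\ba\big)=f(\Xi,q,\ba)\quad\text{almost everywhere}.
$$
For $y\le0<v$ we have $\chi^+=1$ and $\chi^-=0$. Comparing the two identities, we see that $f$ does not depend on $q$, and consequently that it is invariant under the addition of a line. The Poincar\'e inequality for Poisson processes \cite[Theorem 18.7]{LP17} bounds the variance of a functional by the integrated mean square of its increments under addition of a point. Thus $f$ depends on $\ba$ only. Finally $f$ is $\hat S$-invariant, and $\alpha^{\otimes\Z}$ is ergodic under the shift. So $f$ is constant.
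\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Every local partition $Q$ fulfills $\limsup_{n\to\infty}n^{-1/2}\Ex_n(Q)\le\kappa_0$. In particular $\kappa(T)\le\kappa_0$. Moreover, $T$ has infinite entropy.
\end{proposition}
\begin{proof}
Let $Q$ have radius $u$. In this proof constants may depend on $Q$, and $n$ is large. Put $e(t):=n^{1/4}+|t|^{3/5}$ and $g(t):=(\ell_*+u)(e(t)+1)$. Consider the regions
$$
\mathcal D^-:=\{(t,z)\in\R^2\,|\,t\le0,\ |z|\le g(t)\},\quad\mathcal D^+:=\{(t,z)\in\R^2\,|\,0\le t\le n,\ |z|\le g(t)\}.
$$
Let $G^-$ and $G^+$ be the events that $|J_t|\le e(t)$ for all integers $t<0$ and $0\le t<n$, respectively. By Lemma \ref{lem:current}(ii) their complements have probability $O(n^{-2})$. For $(t,z)\in\mathcal D^\pm$, a line contributing to \eqref{eqn:N} crosses the path from $(0,0)$ via $(t,0)$ to $(t,z)$, and so it meets $\mathcal D^\pm$.

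We first count the lines which meet both regions. Let
$$
\psi(v):=\sup_{s\ge0}(g(s)-|v|s)\le C(n^{1/4}+|v|^{-3/2}).
$$
A line with $v>0$ can meet $\mathcal D^-$ only if $y\ge-\psi(v)$, and $\mathcal D^+$ only if $y\le\psi(v)$. The case $v<0$ is symmetric. Hence a line meeting both regions fulfills $|y|\le\min\{\psi(v),g(n)+|v|n\}$. Using the first bound for $|v|\ge n^{-2/5}$ and the second one otherwise, we find that the expected number of such lines is $O(n^{1/4})$.

Let $\mathcal F$ be the $\sigma$-field generated by $q$, $\ba$ and the lines meeting $\mathcal D^-$, which include $\Xi_0$. The set $\Xi^+$ of the remaining lines is independent of $\mathcal F$. By \eqref{eqn:JN} and \eqref{eqn:timet}, we have $G^-\in\mathcal F$, and on $G^-$ the sequence $Q_{(-\infty,0)}$ is $\mathcal F$-measurable. Write $B:=Q_{[0,n)}$, and let $\mathsf H(B\,|\,\mathcal F)$ be the random entropy of the conditional law of $B$, which is at most $Cn$. Then
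\begin{equation}\label{eqn:conditional}
n\,h(T,Q)\ge H\big(B\,|\,\mathcal F\vee\sigma(Q_{(-\infty,0)})\big)\ge\E\big[1_{G^-}\mathsf H(B\,|\,\mathcal F)\big]\ge H(B\,|\,\mathcal F)-C/n.
\end{equation}
Thus $\Ex_n(Q)\le I(B;\mathcal F)+C/n$.

Next we define a discrete variable $Y$ such that $B$ is a function of $(\Xi^+,Y)$. The \emph{type} of a line $(y,v)$ is the list of truth values of the inequalities
$$
v\le v',\qquad y+vt+\sum_{a\in A}n_a\ell_a\le y'.
$$
Here $t$ and the $n_a$ are integers with $0\le t<n$ and $|n_a|\le n$, while $y'$ and $v'$ run through $0$ and the coordinates of the corners of the rectangles defining $Q$. These are polynomially many half planes in $\R^2$, so there are at most $n^C$ types. The variable $Y$ records whether $G^+$ holds. If not, it records $B$. If so, it records $q$, the interval $\mathcal R_n$, the species within distance $u+1$ of $\mathcal R_n$, and the list of the types of the lines meeting both regions. On $G^+$ these data and $\Xi^+$ allow us to test \eqref{eqn:JN} for all $0\le t<n$ and all $j\in\mathcal R_n$ with $|j|\le e(t)$. So they determine $J_t$, and then $Q\circ T^t$ by \eqref{eqn:timet}. By independence of $\Xi^+$ and $\mathcal F$,
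$$
I(B;\mathcal F)\le I(\Xi^+,Y;\mathcal F)=I(Y;\mathcal F\,|\,\Xi^+)\le H(Y).
$$

The entropy $H(Y)$ is at most the mean of any length function satisfying Kraft's inequality. Assign the length $\iota(a)$ to a species $a$, the length $C\log(2+|j|)$ to an integer $j$, the length $C\log n$ to a type, and the length $Cn$ to a value of $B$. We obtain
$$
H(Y)\le\E\sum_{i\in\mathcal R_n}\iota(a_i)+O(n^{1/4}\log n).
$$
Together with \eqref{eqn:range} this proves the bound on $\Ex_n(Q)$.

For the last assertion take $u=1$, and let $Z$ be the restriction of $\Xi$ to $(0,1]\times\R$. With a positive probability independent of $n$, the set $Z\circ T^{n-1}$ contains a point with $v>1$. On $G^+$ the corresponding line has $y\le g(n)-(n-1)<-\psi(v)$, so it belongs to $\Xi^+$. Fix $n$ so large that this event meets $G^-\cap G^+$ in a set of positive measure. Almost surely no velocity of $\Xi^+$ lies in a given $\mathcal F$-measurable countable set. Hence on a subset of $G^-$ of positive measure the conditional law of $Z\circ T^{n-1}$ given $\mathcal F$ is not purely atomic. Let $Q_m$, $m\in\N$, be refining local partitions of radius $1$ which generate $\sigma(Z)$. On that subset $\mathsf H(Q_m\circ T^{n-1}\,|\,\mathcal F)\uparrow\infty$. Since $\mathcal F$ and $G^-$ do not depend on $m$, the first two inequalities in \eqref{eqn:conditional} give $h(T,Q_m)\to\infty$.
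\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
$\kappa(T)\ge\kappa_0$.
\end{proposition}
\begin{proof}
Fix $w\ge2$. We apply Lemma \ref{lem:reading} to a union of many short Cantor sets. For large $n$ put
$$
k:=\lceil\log_2(\log^2n)\rceil,\quad M:=\big\lceil2^{-k}\sqrt{n/w}\,\big\rceil,\quad\Delta:=\lfloor n/M\rfloor,\quad F:=\bigcup_{0\le j<M}(j\Delta+K_k),
$$
and $V:=V(F)$. As $n\to\infty$, $\max K_k$ is bounded by a power of $\log n$ and is therefore $o(\Delta)$. Hence $F\subset[0,n)$, $\sharp F\sim\sqrt{n/w}$, and the uniform distribution on $F/n$ converges to Lebesgue measure on $[0,1]$. By Lemma \ref{lem:cantor},
\begin{equation}\label{eqn:costF}
\cost(F)\le M\cost(K_k)+M\log n\le C\sqrt{n/w}\,\log w.
\end{equation}

We show that $V$ fills most of $\mathcal R_n$. Consider the random probability density
$$
f_n(x):=\frac{\sqrt n}{w\,\sharp F}\sum_{t\in F}1_{[J_t,J_t+w)}(x\sqrt n),\quad x\in\R.
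$$
The set $\{f_n>0\}$ has Lebesgue measure $n^{-1/2}\sharp V$, and
$$
\E\Vert f_n\Vert_{L^2}^2=\frac{\sqrt n}{(w\,\sharp F)^2}\sum_{s,t\in F}\E\,(w-|J_t-J_s|)^+.
$$
By Lemma \ref{lem:cantor}, pairs from the same translate of $K_k$ contribute at most $C\sqrt n/(w\,\sharp F)\le Cw^{-1/2}$. For $s$, $t$ in the translates with indices $j\ne j'$ we have $|t-s|=(1+o(1))|j-j'|\Delta$. Since $\sum_i(w-|i|)^+=w^2$, Lemma \ref{lem:current}(iii) bounds the corresponding summand by $(1+o(1))(w^2+Cw)(2\pi\sigma^2|j-j'|\Delta)^{-1/2}$. Consequently
\begin{equation}\label{eqn:L2}
\limsup_{n\to\infty}\E\Vert f_n\Vert_{L^2}^2\le\int_0^1\!\!\int_0^1\frac{ds\,dt}{\sqrt{2\pi\sigma^2|t-s|}}+\frac C{\sqrt w}=\E\Vert\mathcal L\Vert_{L^2}^2+\frac C{\sqrt w},
\end{equation}
where $\mathcal L$ is the occupation density up to time $1$ of $\sigma$ times a standard Brownian motion.

By Skorokhod's representation theorem we may assume that the convergence in Lemma \ref{lem:current}(i) is almost sure and uniform. Then $f_n\,dx\to\mathcal L\,dx$ weakly. Since $\mathcal L$ is bounded and continuous, $(f_n,\mathcal L)_{L^2}\to\Vert\mathcal L\Vert_{L^2}^2$ almost surely. Fatou's lemma and \eqref{eqn:L2} yield $\limsup_n\E\Vert f_n-\mathcal L\Vert_{L^2}^2\le Cw^{-1/2}$. Writing $|\cdot|$ for Lebesgue measure, we get from Chebyshev's inequality
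$$
\liminf_{n\to\infty}n^{-1/2}\,\E\,\sharp V\ge\E\,|\{\mathcal L>w^{-1/8}\}|-Cw^{-1/4}.
$$
For fixed $x$, almost surely $\mathcal L(x)>0$ if and only if $x$ is hit before time $1$. So the right-hand side tends to $\sigma\sqrt{8/\pi}$ as $w\to\infty$. Since $\sharp(V\setminus\mathcal R_n)\le w$, it follows from \eqref{eqn:range} that
$$
\delta_w:=\limsup_{n\to\infty}n^{-1/2}\,\E\,\sharp(\mathcal R_n\setminus V)\to0\quad\text{as }w\to\infty.
$$

Finally, $-\log\nu[\ba|_V]\ge\sum_{i\in\mathcal R_n}\iota(a_i)-C\,\sharp(\mathcal R_n\setminus V)-C$. By Lemma \ref{lem:reading}, \eqref{eqn:range} and \eqref{eqn:costF}, every $Q$ with $\mu(Q\ne P_w)<\varepsilon_w$ fulfills
$$
\liminf_{n\to\infty}n^{-1/2}\Ex_n(Q)\ge\kappa_0-C\delta_w-Cw^{-1/2}\log w.
$$
Every dense family contains such a $Q$, so the right-hand side is a lower bound for $\kappa(T)$. Let $w\to\infty$.
\end{proof}

\section{The isomorphism problem for the equilibrium flow}\label{sec:last}

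Recall that a flow is called Bernoulli if its time $t$ maps, $t\ne0$, are isomorphic to Bernoulli shifts. The preceding sections combine to give our main theorem.

\begin{theorem}\label{thm:main}
Consider a mixture of at least two species with arbitrary positive masses and with potentials fulfilling (NP), (C) and (FR). Let $\beta>0$, $p>0$ and $z_a>0$, $a\in A$, and let $(\Gamma,\mu,(T_t)_{t\in\R})$ be the equilibrium flow.
\begin{enumerate}
\item $T_1$ is not isomorphic to a Bernoulli shift. In particular, the flow is not Bernoulli.
\item For hard rods of mass $1$ the flow is a K-flow of infinite entropy, and
$$
\kappa(T_1)=\frac4{\sqrt\pi}\,\rho\,h_\alpha\sqrt D,
$$
with $D$ as in \eqref{eqn:D}. Hence two such mixtures with different values of $\rho h_\alpha\sqrt D$ have non-isomorphic flows, and even non-isomorphic time one maps. For fixed lengths, composition and density, the flows at different temperatures are pairwise non-isomorphic.
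\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows from Lemma \ref{lem:bernoulli} and Theorem \ref{thm:unbounded}. Part (ii) follows from Propositions \ref{prop:K}, \ref{prop:upper} and \ref{prop:lower}, since $h_\alpha>0$ and $D$ is a positive multiple of $\beta^{-1/2}$.
\end{proof}

\begin{remark}
It is essential that the gas is at rest, since Lemma \ref{lem:info} relies on $J_t=o(t)$. We do not know whether $\kappa$ is a complete invariant within the family in (ii).
\end{remark}

\section*{Appendix}

Here we prove the estimates for the hard rod current used in Section \ref{sec:rods}. Part (i) is a variant of the classical invariance principle for colliding point particles \cite{Sp69}.

\begin{proof}[Proof of Lemma \ref{lem:current}]
If $J_t=j>0$, then \eqref{eqn:JN} gives $N_t(0)\ge N_t(-\Lambda_j)\ge j$. If $J_t=j<0$, it gives $N_t(0)\le N_t(-\Lambda_{j+1})\le j$. Thus $|J_t|\le|N_t(0)|$.

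Replace $\Xi_0$ by an independent Poisson process $\tilde\Xi_0$ in the same strip, so that the resulting set of lines has law $\mathsf P$. Define $\tilde N_t(z)$ from these lines by \eqref{eqn:N} with $q=0$. Then for all $t$ and $z$
$$
|N_t(z)-\tilde N_t(z)|\le\zeta:=2\,\sharp\Xi_0+\sharp\tilde\Xi_0,
$$
and $\zeta$ has finite moments of all orders. Each line crosses $z=0$ once. So $t\mapsto\tilde N_t(0)$ is a two-sided continuous time simple symmetric random walk, with jump rate
$$
\lambda:=p\sqrt{2/(\pi\beta)}=(1+p\bar\ell)^2\sigma^2.
$$

(i) The moment bound follows from Doob's inequality. At each fixed time the positions of the lines form a Poisson process of intensity $p$. By Poisson tail bounds, with probability tending to $1$,
$$
|\tilde N_t(z)-\tilde N_t(0)-pz|\le n^{2/5}\quad\text{for all }t\in\{0,\dots,n\},\ |z|\le n^{2/3}.
$$
Moreover, $\Lambda_j=\bar\ell j+o(|j|)$ almost surely. Inserting this into \eqref{eqn:JN} and using the moment bound, we find that
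$$
n^{-1/2}\max_{0\le t\le n}\big|(1+p\bar\ell)J_t-\tilde N_t(0)\big|\to0
$$
in probability. Donsker's theorem completes the proof.

(ii) Let $x:=\frac12n^{1/4}+|t|^{3/5}$. Since $|t|\le x^{5/3}$, Bernstein's inequality bounds the probability of $|\tilde N_t(0)|>x$ by $2\exp(-x^2/(2\lambda|t|+2x))\le2\exp(-cx^{1/3})$. The sum over $t\in\Z$ is $O(n^{-2})$, and so is the probability of $\zeta>\frac12n^{1/4}$.

(iii) Put $u:=(|j|+1)\ell_*$ and
$$
W_t:=\sharp\{(y,v)\in\Xi\,|\,y>0,\ y+vt<-u\}-\sharp\{(y,v)\in\Xi\,|\,y\le-\ell_*,\ y+vt>u\}.
$$
This is a difference of independent Poisson variables whose means add up to $\lambda t+O(1)$. By Fourier inversion,
$$
\max_{i\in\Z}\mu(W_t=i)\le\frac1{2\pi}\int_{-\pi}^\pi e^{-(\lambda t+O(1))(1-\cos s)}\,ds=\frac{1+o(1)}{\sqrt{2\pi\lambda t}}.
$$
The variable $W_t$ is independent of the pair consisting of $\ba$ and $(N_t(z)-W_t)_{|z|\le u}$. By \eqref{eqn:JN}, $J_t=j$ holds exactly if $W_t$ lies in an interval of integers determined by this pair, which has $1+N_t(-\Lambda_j)-N_t(-\Lambda_{j+1})$ elements. The last difference counts the lines in a subinterval of $[-u,u]$ of length $\ell_{a_j}$ at time $t$. The lines of $\Xi\setminus\Xi_0$ contribute at most $p\,\E\ell_{a_j}$ to its mean. Those of $\Xi_0$ contribute $o(1)$, since they eventually leave $[-u,u]$. Hence
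$$
\limsup_{t\to\infty}\sqrt{2\pi\lambda t}\,\mu(J_t=j)\le1+p\,\E\ell_{a_j}.
$$
We have $\E\ell_{a_j}=\bar\ell$ for $j\ne0$ and $\E\ell_{a_0}\le\ell_*$, which proves the assertion.
\end{proof}

\end{document}
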